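\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theo}{\bf THEOREM}[section]
\newtheorem{lem}[theo]{\bf LEMMA}
\newtheorem{pro}[theo]{\bf PROPOSITION}
\newtheorem{cor}[theo]{\bf COROLLARY}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\no}{\noindent}
\newcommand{\fin}{\hfill\rule{2.5mm}{2.5mm}\medskip}

\begin{document}

\title{A decreasing functional and the blow-up rate for higher-order semilinear parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\no We study the equation $\partial_tu+(-\Delta)^mu=|u|^{p-1}u$, within a class of perturbed systems which also contains the variational complex Ginzburg--Landau equation. No functional of Giga--Kohn type is known for these problems. We construct a weighted energy which decreases up to an arbitrarily small exponential loss in similarity time. We deduce that every blow-up solution has the rate of the ODE $u'=u^p$ when $(N-2)p<N+2$, hence for all $p>1$ in dimensions one and two. For radial solutions, we obtain the whole Sobolev subcritical range $(N-2m)p<N+2m$.
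\end{abstract}

\section{Introduction}

The subject of this paper is the blow-up rate for the semilinear parabolic system
\begin{equation}\label{eq}
\left\{
\begin{array}{ll}
A\partial_tu+(-\Delta)^mu=f(u)+g(u,\nabla u,\dots,\nabla^mu)&\text{in }\Omega\times(0,T),\\[1mm]
u=\partial_\nu u=\dots=\partial_\nu^{m-1}u=0&\text{on }\partial\Omega\times(0,T),\\[1mm]
u(0)=u_0\in L^\infty(\Omega;\R^n).&
\end{array}\right.
\end{equation}
Here $m,n,N\ge1$, the set $\Omega$ is $\R^N$ or a bounded smooth domain of $\R^N$, and $\nabla^ju$ is the tensor of all space derivatives of order $j$. The matrix $A$ is real and constant, but need not be symmetric. For some $p>1$ and $a,M>0$, we assume the following:
\begin{eqnarray*}
(H_A)&& A\xi\cdot\xi\ge a|\xi|^2\quad\text{for all }\xi\in\R^n;\\
(H_f)&& f=\nabla F\text{ is locally Lipschitz},\quad F(0)=0,\quad |f(\xi)|\le M(1+|\xi|^p),\\
&& \xi\cdot f(\xi)-2F(\xi)\ge M^{-1}|\xi|^{p+1}-M;\\
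(H_g)&& g\text{ is globally Lipschitz}.
\end{eqnarray*}
The main example is the higher-order semilinear heat equation
\begin{equation}\label{poly}
\partial_tu+(-\Delta)^mu=|u|^{p-1}u.
\end{equation}
A second one, in which $A$ is a rotation of $\R^2=\mathbb C$, is the complex Ginzburg--Landau equation
\begin{equation}\label{cgl}
e^{-i\vartheta}\partial_tu=\Delta u+|u|^{p-1}u+bu,\qquad |\vartheta|<\frac\pi2,\quad b\in\mathbb C.
\end{equation}
The class also contains the focusing Swift--Hohenberg equation $\partial_tu+(1+\Delta)^2u=bu+u^3$ with $b\in\R$. After the substitution $u_i=d_i^{-1/2}v_i$, it contains the systems $\partial_tu_i-d_i\Delta u_i=\partial_iF(u)$ with unequal diffusion coefficients $d_i>0$.

\bigskip

\no Problem (\ref{eq}) has a unique maximal solution (see Appendix A). We call $T\in(0,\infty]$ its existence time. If $T<\infty$, then $\|u(t)\|_{L^\infty}$ grows at least like $(T-t)^{-\frac1{p-1}}$, which is the rate of the ODE $u'=u^p$. The blow-up is of \emph{type I} if the matching upper bound holds, and of \emph{type II} otherwise. Our aim is to rule out type II.

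\bigskip

\no For the heat equation, that is (\ref{poly}) with $m=1$, this has been done throughout the range
\begin{equation}\label{range1}
(N-2)p<N+2.
\end{equation}
Giga and Kohn \cite{GK} treated $\R^N$ and convex domains, assuming that $u\ge0$ or $(3N-4)p<3N+8$. Giga, Matsui and Sasayama \cite{GMS1,GMS2} removed this last assumption. Non-convex domains were treated by Quittner \cite{Q} for nonnegative solutions, and by Miura, Takahashi and Zhanpeisov \cite{MTZ} in general. Type II blow-up does occur for $N=4$ and $p=3$ (Schweyer \cite{Sch}).

\bigskip

\no For $m\ge2$, the known results concern the occurrence of blow-up and particular solutions. Galaktionov and Pohozaev \cite{GP} studied the former. Budd, Galaktionov and Williams \cite{BGW} found self-similar solutions by asymptotic and numerical methods. Galaktionov \cite{G} gave a formal catalogue of blow-up patterns of both types for $m=2$. Ghoul, Nguyen and Zaag \cite{GNZ} constructed type I solutions for odd $m$. The situation for Ginzburg--Landau equations is similar: Cazenave, Dickstein and Weissler \cite{CDW} proved blow-up for (\ref{cgl}) with $b=0$ and negative energy, and Masmoudi and Zaag \cite{MaZ} constructed particular type I solutions. To our knowledge, a type I bound for general solutions was not known for any $N$ and $p$, either for (\ref{poly}) with $m\ge2$ or for (\ref{cgl}) with $\vartheta\ne0$.

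\bigskip

\no The obstruction is visible in the similarity variables
\begin{equation}\label{sim}
y=\frac{x-x_0}{(T_0-t)^{\frac1{2m}}},\qquad s=-\log(T_0-t),\qquad w(y,s)=(T_0-t)^{\frac1{p-1}}u(x,t).
\end{equation}
They turn (\ref{poly}) into
\[
\partial_sw=-(-\Delta)^mw-\frac1{2m}\,y\cdot\nabla w-\frac w{p-1}+|w|^{p-1}w,
\]
and type I means that $w$ is bounded when $T_0=T$. For $m=1$, the linear part is symmetric for the weight $e^{-|y|^2/4}$. This gives the Lyapunov functional of Giga and Kohn, on which the results quoted above rest. For $m\ge2$, the linear part is not symmetric for any weight, and there is no maximum principle. Equation (\ref{cgl}) has the same two defects.

\bigskip

\no Hamza and Zaag \cite{HZ} met a different obstruction for perturbations of the conformal wave equation, where the natural functional has too little dissipation. Their idea was to give up exact monotonicity at first. They put a small parameter in the weight, and combined the energy identity with the identity obtained from the multiplier $w$. The resulting functional decreases after multiplication by $e^{-\delta s}$, where $\delta>0$ is as small as one wishes. This gives a rough bound, whose loss is then absorbed by exponentially small factors. We carry this scheme over to (\ref{eq}).

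\bigskip

{\bf Part 1: A rough estimate.} We localize the energy with a very wide weight. Where $|u|\le\lambda^{-\frac{2m}{p-1}}$, we show that energy travels over a distance of order at most $\lambda^{1-m}\tau^{1/2}$ in time $\tau$. If the weight is $\eta^{-1}$ times wider than this distance, the energy flux costs only a factor $e^{\delta s}$, provided that $\eta=\eta(\delta)$ is small. This part holds for all $p>1$. When $m\ge2$, the width of the weight depends on the very bound that we want to prove.

\bigskip

{\bf Part 2: The sharp estimate.} For subcritical $p$, the localized energy is normalized by a factor $e^{-\gamma s}$ with $\gamma>0$, which absorbs the loss when $\delta<\gamma$. Under (\ref{range1}), this works in spite of the large width of the weight. For radial solutions, an iteration first reduces the width to the self-similar one. In both cases, the estimate taken on two different time scales gives the $L^\infty$ bound.

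\bigskip

\no We can now state the results. A constant \emph{depends only on the equation} if it depends only on $N,m,n,p,\Omega,A,f$ and $g$.

\begin{theo}\label{t1}(Blow-up rate for equation (\ref{eq}))\\
Assume that $(N-2)p<N+2$, and let $u$ be a solution of (\ref{eq}). For every finite $T_0\le T$,
\begin{equation}\label{main}
\|u(t)\|_{L^\infty(\Omega)}\le K(T_0-t)^{-\frac1{p-1}}\qquad\text{for all }t\in[0,T_0),
\end{equation}
where $K$ depends only on the equation and on upper bounds for $T_0$ and $\|u_0\|_{L^\infty}$. If $T<\infty$, then for $t$ close to $T$,
\[
0<\ep_0\le(T-t)^{\frac1{p-1}}\|u(t)\|_{L^\infty(\Omega)}\le K,
\]
where $\ep_0$ depends only on the equation.
\end{theo}

\begin{theo}\label{t2}(Blow-up rate for radial solutions of equation (\ref{eq}))\\
Assume that $(N-2m)p<N+2m$, and that $\Omega$ is $\R^N$ or a ball centered at the origin. Then the conclusions of theorem \ref{t1} hold for every solution which depends only on $|x|$ and $t$.
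\end{theo}

\begin{cor}\label{cT}(Continuity of the blow-up time)\\
In the setting of theorem \ref{t1}, the map $u_0\mapsto T\in(0,\infty]$ is continuous on $L^\infty(\Omega;\R^n)$. In the setting of theorem \ref{t2}, its restriction to the data of radial solutions is continuous.
\end{cor}

\no{\bf Remark 1.1.}

\no$\bullet$ For (\ref{poly}), the question is settled for all $m$ and all $p>1$ when $N\le2$, and in the whole Sobolev subcritical range for radial solutions. For (\ref{cgl}), it is settled in the whole Sobolev subcritical range, without symmetry.

\no$\bullet$ We do not settle the case of non-radial solutions with $m\ge2$, $N\ge3$ and $p\ge\frac{N+2}{N-2}$. Ginzburg--Landau equations in which the Laplacian and the nonlinearity carry different phases are outside the class (\ref{eq}).

\medskip

\no{\bf Remark 1.2.} Besides the scheme of \cite{HZ}, we use three known ideas. Bounding a decreasing functional from below by a blow-up criterion is done in \cite{GK}, and in \cite{AM} for waves. Controlling the energy flux by the dissipation, so that energy spreads diffusively, appears in Gallay and Slijep\v cevi\'c \cite{GS}. The choice of a point in section \ref{end} is a form of the usual doubling argument, see \cite{PQS}.

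\medskip

\no Section 2 contains the rough estimate. In section 3, we make it sharp and prove the three statements above. The standard local estimates that we need are collected in Appendix A.

\section{A rough estimate}

In this section, $p>1$ is arbitrary. The constants $C,c>0$ depend only on the equation, and a subscript indicates any further dependence. By lemma \ref{cauchy}, after moving the origin of time forward, we may assume that $u$ is regular up to $t=0$ and that
\begin{equation}\label{M0}
\sum_{j=0}^m\|\nabla^ju(0)\|_{L^\infty}\le M_0,\qquad M_0\ge1.
\end{equation}
We extend $u$ by zero outside $\Omega$, so that $u(t)\in H^m_{loc}(\R^N)$. Space integrals with no stated domain are over $\Omega$.

Fix $x_0\in\R^N$, $R_0>0$, $\sigma\in(0,\frac12]$ and $0\le t_1<T_0<T$ with $T_0\le1$. We write
\[
\tau=T_0-t,\qquad R=R_0\tau^\sigma,\qquad \kappa=\frac{p+1}{p-1},\qquad S=R^N\tau^{-\kappa},\qquad t_2=\frac{t_1+T_0}2.
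\]
Thus $S$ is the size of the energy of the ODE solution on a ball of radius $R$. Given $\eta\in(0,\frac12]$, we say that $R$ is \emph{$\eta$-admissible} if for each $t\in[0,t_2]$ there is $\lambda=\lambda(t)>0$ such that
\begin{equation}\label{adm}
\lambda^{2m}\le\tau\le\eta^2R^2\lambda^{2m-2},\qquad |u(x,t)|^{p-1}\le\lambda^{-2m}\ \text{ for }|x|\ge R.
\end{equation}
The first two inequalities imply
\begin{equation}\label{adm2}
\lambda\le1,\qquad\lambda\le\eta R,\qquad\tau\le R^{2m}.
\end{equation}
No bound on $u$ is required for $|x|<R$; this will be used for radial solutions. The goal of the section is the following estimate.

\begin{pro}\label{rough}
For all $\delta\in(0,1)$, there exist $\eta\in(0,\frac12]$ and $\bar\tau\in(0,1]$, depending only on $\delta$ and on the equation, with the following property. If $T_0\le\bar\tau$ and $R$ is $\eta$-admissible, then
\begin{multline*}
\int_0^{t_1}\tau^{\delta-1}\int_{B(x_0,2R)}\Big(\tau|\partial_tu|^2+|\nabla^mu|^2+|u|^{p+1}\Big)dx\,dt\\
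\le C_\delta\Big(M_0^{p+1}R_0^N+\int_0^{t_2}\tau^{\delta-1}S\,dt\Big).
\end{multline*}
\end{pro}

\subsection{Weighted energy estimates}

Fix a smooth radial nonincreasing function $\Phi:\R^N\to(0,1]$, equal to $1$ for $|y|\le2$ and to $|y|^{-N-1}$ for $|y|\ge3$. Set
\[
\Phi_0=\Phi\Big(\frac xR\Big),\qquad\Phi_1=\Phi\Big(\frac{x-x_0}R\Big),\qquad\phi=1-(1-\Phi_0)(1-\Phi_1).
\]
Then $\phi=1$ on $B(0,2R)\cup B(x_0,2R)$, and $\max(\Phi_0,\Phi_1)\le\phi\le\Phi_0+\Phi_1$. The functions $\Phi$ and $y\cdot\nabla\Phi\le0$ are bounded by $C\Phi$, together with their derivatives of order at most $m$. Since $\tau R'=-\sigma R$, it follows that for $0\le j\le m$,
\begin{equation}\label{weight}
\partial_t\phi\le0,\qquad|\nabla^j\phi|+\tau|\nabla^j\partial_t\phi|\le CR^{-j}\phi,\qquad\int\phi\le CR^N\le CS.
\end{equation}
In particular, $\phi$ varies by a bounded factor on any ball of radius $R$. We introduce the energy density $e=\frac12|\nabla^mu|^2-F(u)$ and the functionals
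\begin{gather*}
E=\int\phi\,e,\qquad P=\int\phi\big(|\nabla^mu|^2+|u|^{p+1}\big),\qquad D=\int\phi|\partial_tu|^2,\\
G(t)=\tau^\delta E(t)-\Theta\int_0^t(T_0-t')^{\delta-1}S(t')\,dt',
\end{gather*}
where the constant $\Theta=\Theta(\delta)$ is chosen below. In the variables (\ref{sim}), $\tau^\delta=e^{-\delta s}$, so $G$ plays the role of the functional $G_\eta$ of \cite{HZ}.

From now on, $R$ is $\eta$-admissible and $t\in[0,t_2]$. We record three inequalities. First, Young's inequality gives, for all $\ep>0$,
\begin{equation}\label{young}
\tau^{-1}\int\phi|u|^2\le\ep P+C_\ep S.
\end{equation}
Next, we sum the usual interpolation inequality over a grid of cubes of side $r$. For $0<r\le R$ and $0\le j\le m$, this gives
\begin{equation}\label{interp}
\int\phi|\nabla^ju|^2\le C\int\phi\Big(r^{2m-2j}|\nabla^mu|^2+r^{-2j}|u|^2\Big).
\end{equation}
Finally, take $r=\tau^{\frac1{2m}}\le\min(1,R)$ in (\ref{interp}). Using $(H_g)$ and (\ref{young}), we get
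\begin{equation}\label{gbound}
\int\phi|g|^2\le C(P+S).
\end{equation}

\no The first lemma estimates the energy flux.

\begin{lem}\label{flux}
There is $\eta_0>0$, depending only on the equation, such that for $\eta\le\eta_0$,
\[
\frac{dE}{dt}\le\int\partial_t\phi\,e-\frac a2D+C\,\frac{\eta^2+\tau}\tau\,(P+S).
\]
\end{lem}

\no{\it Proof:} We differentiate $E$ and integrate by parts $m$ times. This is done on difference quotients in time, which satisfy the boundary conditions; lemma \ref{cauchy} allows us to pass to the limit. Using (\ref{eq}), we obtain
\[
\frac{dE}{dt}=\int\partial_t\phi\,e-\int\phi\,A\partial_tu\cdot\partial_tu+\int\partial_tu\cdot(\phi g+Z),
\]
where $|Z|\le C\sum_{j=1}^m|\nabla^j\phi||\nabla^{2m-j}u|$. Since $\phi$ is constant on $B(0,2R)$, we deduce from $(H_A)$, (\ref{weight}) and (\ref{gbound}) that
\begin{equation}\label{dE}
\frac{dE}{dt}\le\int\partial_t\phi\,e-\frac{3a}4D+C(P+S)+C\Sigma,
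\end{equation}
with
\[
\Sigma=\sum_{j=1}^mR^{-2j}\int_{\Omega\setminus B(0,2R)}\phi|\nabla^{2m-j}u|^2.
\]
Cover $\Omega\setminus B(0,2R)$ by balls of radius $\lambda$ centered in this set, whose doubles have bounded overlap. As $2\lambda\le R$, the doubled balls lie in $\{|x|\ge R\}$, and $\phi$ varies by a bounded factor on each of them. Lemma \ref{elliptic} then gives
\[
\Sigma\le C\,\frac{\lambda^2}{R^2}\int_{\Omega\setminus B(0,R)}\phi\Big(|\Delta^mu|^2+\lambda^{-2m}|\nabla^mu|^2\Big).
\]
In $\Omega\setminus B(0,R)$, equation (\ref{eq}) and (\ref{adm}) show that
\[
|\Delta^mu|^2\le C\Big(|\partial_tu|^2+|g|^2+1+\lambda^{-2m}|u|^{p+1}\Big).
\]
Hence, by (\ref{gbound}), (\ref{adm}) and (\ref{adm2}),
\[
\Sigma\le C\,\frac{\lambda^2}{R^2}\Big(D+\lambda^{-2m}(P+S)\Big)\le C\eta^2D+C\,\frac{\eta^2}\tau(P+S).
\]
We insert this in (\ref{dE}) and take $\eta_0$ small.\fin

\no The density $e$ has no sign. The second lemma shows that its weighted integrals are nevertheless coercive, up to an error which is sublinear in the dissipation.

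\begin{lem}\label{virial}
Let $\delta\in(0,1)$, let $\psi$ be either $\phi$ or $\delta\phi-\tau\partial_t\phi$, and let $\omega=\frac{p+1}{2p}\in(0,1)$. Then
\[
\int\psi\,e\ge c_\delta P-C_\delta S-C_\delta S^{1-\omega}(\tau D)^\omega.
\]
The constants do not depend on $\eta$.
\end{lem}

\no{\it Proof:} By (\ref{weight}), we have $\psi\ge\delta\phi$ and $|\nabla^j\psi|\le CR^{-j}\phi$ for $0\le j\le m$. Since $|F(\xi)|\le C(1+|\xi|^{p+1})$, hypothesis $(H_f)$ provides $\theta>2$ such that $\xi\cdot f(\xi)-\theta F(\xi)\ge c|\xi|^{p+1}-C$. Therefore,
\begin{equation}\label{coer}
\int\psi\,e\ge\frac V\theta+c\delta P-CS,\qquad\text{where }V=\int\psi\big(|\nabla^mu|^2-u\cdot f(u)\big).
\end{equation}
Testing (\ref{eq}) against $\psi u$, we find $|V|\le C(V_1+V_2+V_3)$, with
\[
V_1=\int\phi|u||\partial_tu|,\qquad V_2=\int\phi|u||g|,\qquad V_3=\sum_{j=0}^{m-1}R^{j-m}\int\phi|\nabla^mu||\nabla^ju|.
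\]
Let $\ep\in(0,1)$. By the inequalities of Young and H\"older, and since $\kappa(1-\omega)=\omega$,
\[
V_1\le\ep P+C_\ep\int\phi|\partial_tu|^{2\omega}\le\ep P+C_\ep R^{N(1-\omega)}D^\omega=\ep P+C_\ep S^{1-\omega}(\tau D)^\omega.
\]
By (\ref{gbound}), (\ref{young}) and $\tau\le1$,
\[
V_2\le\ep(P+S)+C_\ep\int\phi|u|^2\le2\ep P+C_\ep S.
\]
For $V_3$, we use (\ref{interp}) with $r=\ep R$, then $R^{-2m}\le\tau^{-1}$ and (\ref{young}):
\begin{align*}
V_3&\le\ep P+\frac C\ep\sum_{j=0}^{m-1}R^{2j-2m}\int\phi|\nabla^ju|^2\\
&\le C\ep P+C_\ep R^{-2m}\int\phi|u|^2\le C\ep P+C_\ep S.
\end{align*}
The lemma follows from (\ref{coer}) when $\ep$ is a small multiple of $\delta$.\fin

\no The two lemmas together give the monotonicity of $G$.

\begin{pro}\label{decr}(A decreasing functional for equation (\ref{eq}))\\
For all $\delta\in(0,1)$, there exist $\eta$, $\bar\tau$ and $\Theta$, depending only on $\delta$ and on the equation, such that if $T_0\le\bar\tau$ and $R$ is $\eta$-admissible, then
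\begin{equation}\label{dG}
\frac{dG}{dt}\le-c_\delta\,\tau^{\delta-1}(P+\tau D)\qquad\text{on }[0,t_2].
\end{equation}
\end{pro}

\no{\it Proof:} Let $\psi=\delta\phi-\tau\partial_t\phi$ and $\eta\le\eta_0$. By lemma \ref{flux},
\[
\tau^{1-\delta}\frac d{dt}(\tau^\delta E)\le-\int\psi\,e-\frac a2\tau D+C(\eta^2+\bar\tau)(P+S).
\]
We apply lemma \ref{virial}, and bound its last term by $\frac a4\tau D+C_\delta S$. The right-hand side is then at most
\[
-\big(c_\delta-C(\eta^2+\bar\tau)\big)P-\frac a4\tau D+C_\delta S.
\]
It remains to choose $\eta$ and $\bar\tau$ with $C(\eta^2+\bar\tau)\le c_\delta/2$, and $\Theta=C_\delta$.\fin

\subsection{Proof of proposition \ref{rough}}

We fix $\eta$, $\bar\tau$ and $\Theta$ as in proposition \ref{decr}, and set $I=\int_0^{t_2}\tau^{\delta-1}S\,dt$. The next lemma is a blow-up criterion: if $G(t_1)$ were too negative, the solution could not exist up to time $t_2$.

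\begin{lem}\label{crit}
Under the hypotheses of proposition \ref{decr}, we have $G(t_1)\ge-C_\delta I$.
\end{lem}

\no{\it Proof:} On $[t_1,t_2]$, the function $\tau^\delta S$ varies by a bounded factor, and $\int_{t_1}^{t_2}dt/\tau=\log2$. Hence $\tau^\delta S\le CI$ on this interval. Lemma \ref{virial} with $\psi=\phi$ gives there
\[
-G\le C_\delta I+C_\delta I^{1-\omega}(\tau^{1+\delta}D)^\omega.
\]
By (\ref{dG}), the function $Y=-G/I$ is nondecreasing and satisfies
\[
Y\le C_1+C_1(\tau Y')^\omega\qquad\text{on }[t_1,t_2],
\]
for some $C_1=C_1(\delta)$. If $Y(t_1)\le2C_1$, we are done. Otherwise, $\tau Y'\ge(Y/2C_1)^{1/\omega}$ on $[t_1,t_2]$, so that
\[
\log2\le\int_{Y(t_1)}^\infty\Big(\frac{2C_1}z\Big)^{1/\omega}dz.
\]
Since $\omega<1$, this bounds $Y(t_1)$.\fin

\no{\it Proof of proposition \ref{rough}:} By (\ref{M0}) and $T_0\le1$, we have $G(0)\le CM_0^{p+1}R_0^N$. We integrate (\ref{dG}) over $[0,t_1]$, apply lemma \ref{crit}, and recall that $\phi=1$ on $B(x_0,2R)$.\fin

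\section{Boundedness in similarity variables}

We proceed in three steps:
\begin{itemize}
\item we remove the loss $\tau^{-\delta}$ from proposition \ref{rough};
\item for radial solutions, we show that a fixed multiple of the self-similar radius is admissible;
\item we prove the two theorems and the corollary.
\end{itemize}
When $m=1$ or $N\le2$, theorem \ref{t2} is contained in theorem \ref{t1}. We may therefore assume that we are in one of the following cases, and we choose $\sigma$ accordingly:
\begin{itemize}
\item[(a)] $(N-2)p<N+2$, and $\sigma=\frac12$;
\item[(b)] $u$ is radial, $m\ge2$, $N\ge3$, $(N-2m)p<N+2m$, and $\sigma=\frac1{2m}$.
\end{itemize}
In each case, the condition on $p$ says exactly that
\[
\gamma:=\kappa-N\sigma>0.
\]
We fix $\delta=\frac12\min(\gamma,1)$, and take $\eta$ and $\bar\tau$ from proposition \ref{rough}. They depend only on the equation. We keep assumption (\ref{M0}), and write $K$ for constants which depend only on the equation and on $M_0$.

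\subsection{The sharp estimate}

\begin{pro}\label{sharp}
Let $0\le t_1<T_0<T$ with $T_0\le\bar\tau$, and assume that $\ell:=T_0-t_1\le t_1$. If $R=R_0\tau^\sigma$ is $\eta$-admissible, then for all $x_0\in\R^N$,
\[
\int_{t_1-\ell}^{t_1}\int_{B(x_0,2R_0\ell^\sigma)}\Big(|\partial_tu|^2+\frac{|\nabla^mu|^2+|u|^{p+1}}\ell\Big)dx\,dt\le KR_0^N\ell^{-\gamma}.
\]
\end{pro}

\no{\it Proof:} We have $S=R_0^N\tau^{-\gamma}$, $\delta<\gamma$ and $\ell\le1$. The right-hand side in proposition \ref{rough} is therefore at most
\[
KR_0^N\Big(1+\int_{\ell/2}^\infty\tau^{\delta-\gamma-1}d\tau\Big)\le KR_0^N\ell^{\delta-\gamma}.
\]
On the left-hand side, we keep only the times at which $\ell\le\tau\le2\ell$. We then divide by $\ell^\delta$.\fin

\subsection{Radial solutions away from the origin}

\begin{pro}\label{radial}
In case (b), there exists $\rho_0\ge1$, depending only on the equation and on $M_0$, such that $R=\rho_0\tau^{\frac1{2m}}$ is $\eta$-admissible for all $0\le t_1<T_0<T$ with $T_0\le\bar\tau$.
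\end{pro}

\no{\it Proof:} Fix $T_0$. For $\rho\ge1/\eta$, consider the property
\[
(\mathcal P_\rho)\qquad\tau|u(x,t)|^{p-1}\le(\eta\rho)^{\frac{2m}{m-1}}\quad\text{for all }t\in[0,T_0)\text{ and }|x|\ge\rho\,\tau^{\frac1{2m}}.
\]
It implies that $R=\rho\,\tau^{\frac1{2m}}$ is $\eta$-admissible for every $t_1<T_0$. Indeed, (\ref{adm}) holds with $\lambda=\tau^{\frac1{2m}}(\eta\rho)^{-\frac1{m-1}}$.

Since $T_0<T$, the solution is bounded on $[0,T_0]$, so $(\mathcal P_\rho)$ holds for all large $\rho$. It is thus enough to find $\rho_0\ge2/\eta$, depending only on the equation and on $M_0$, such that
\begin{equation}\label{iter}
(\mathcal P_\rho)\ \Longrightarrow\ (\mathcal P_{\rho/2})\qquad\text{for all }\rho\ge\rho_0.
\end{equation}
Starting from $2^k\rho_0$ with $k$ large, we then reach $(\mathcal P_{\rho_0})$.

Assume $(\mathcal P_\rho)$ with $\rho\ge2/\eta\ge4$. Let $t_0\in[0,T_0)$, $\tau_0=T_0-t_0$, and $x_0=\tau_0^{\frac1{2m}}y_0$ with $r_0:=|y_0|\ge\rho/2$. Set
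\[
v(y,s)=\tau_0^{\frac1{p-1}}u\big(\tau_0^{\frac1{2m}}y,\,t_0+\tau_0s\big).
\]
Proposition \ref{sharp}, with $\ell=\tau_0/2$ and $t_1=t_0+\ell$, gives after rescaling
\[
\int_0^{1/2}\int_{B(y_0,\rho)}\big(|\partial_sv|^2+|\nabla^mv|^2+|v|^{p+1}\big)dy\,ds\le K\rho^N.
\]
For $r\in[r_0,r_0+1]$, the sphere $\{|y|=r\}$ meets $B(y_0,\rho)$ in a cap of area at least $c\rho^{N-1}$, because $r\ge\rho/2$. We view $v$ as a function of $(r,s)$. Since $|\partial_r^mv|\le|\nabla^mv|$, we obtain
\begin{equation}\label{oneD}
\int_0^{1/2}\int_{r_0}^{r_0+1}\big(|\partial_sv|^2+|\partial_r^mv|^2+|v|^{p+1}\big)dr\,ds\le K\rho.
\end{equation}
Let $J=(0,1)$. The space $L^2(J;H^m(J))\cap H^1(J;L^2(J))$ embeds in $C(\bar J;H^{m/2}(J))$, see \cite[Chapter 1]{LM}. As $m\ge2$, every function $z(r,s)$ in this space satisfies
\[
|z(0,0)|^2\le C\iint_{J^2}\big(|\partial_sz|^2+|\partial_r^mz|^2\big)+C\Big(\iint_{J^2}|z|^{p+1}\Big)^{\frac2{p+1}}.
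\]
We apply this to $z(r,s)=v(r_0+dr,d^ms)$, where $d=\rho^{-\frac1{m-1}}$. Note that $d\le1$ and $d^m\le\frac12$. By (\ref{oneD}),
\[
|v(r_0,0)|^2\le Kd^{m-1}\rho+K\big(d^{-m-1}\rho\big)^{\frac2{p+1}}\le K\rho^{\frac{2m}{m-1}\cdot\frac2{p+1}}.
\]
In terms of $u$, this reads
\[
\tau_0|u(x_0,t_0)|^{p-1}\le K\rho^{\frac{2m}{m-1}\cdot\frac{p-1}{p+1}}.
\]
Since $\frac{p-1}{p+1}<1$, the right-hand side is at most $(\eta\rho/2)^{\frac{2m}{m-1}}$ once $\rho\ge\rho_0$, with $\rho_0$ depending only on the equation and on $M_0$. This proves (\ref{iter}).\fin

\subsection{Proof of the main results}\label{end}

\no{\it Proof of theorems \ref{t1} and \ref{t2}:} By lemma \ref{cauchy}, $T-t>c_0\max(1,\|u(t)\|_{L^\infty})^{1-p}$. This gives the lower bound as soon as $T-t<c_0$. We now prove (\ref{main}).

\medskip

\no{\it Step 1: Reduction.} It is enough to prove (\ref{main}) when $T_0\le\bar\tau$. Indeed, if $T_0>\bar\tau$, the estimate on $[0,\bar\tau)$ bounds $u$ on $[0,\bar\tau/2]$. We restart at time $\bar\tau/2$, and repeat this at most $2T_0/\bar\tau$ times.

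Let $\mu_0\ge1$ be an upper bound for $\|u_0\|_{L^\infty}$. Lemma \ref{cauchy} bounds $u$ up to time $c_0\mu_0^{1-p}$. If $T_0$ exceeds this time, we take it as the new origin, and (\ref{M0}) holds with $M_0$ depending only on $\mu_0$ and on the equation. Finally, the case $T_0=T$ follows from the case $T_0<T$ by a limit.

We thus assume (\ref{M0}), fix $T_1<T$ with $0<T_1\le\bar\tau$, and have to show that the finite quantity
\[
L=\sup_{0\le t<T_1}(T_1-t)^{\frac1{p-1}}\|u(t)\|_{L^\infty}
\]
is at most $K$. We may assume that $L>2^{\frac p{p-1}}C_0M_0$, where $C_0$ is the constant of lemma \ref{cauchy}.

\medskip

\no{\it Step 2: Choice of a point.} Pick $(x_0,t_1)$ with $(T_1-t_1)^{\frac1{p-1}}|u(x_0,t_1)|\ge L/2$, and set
\[
h=\frac{T_1-t_1}2,\qquad\mu=Lh^{-\frac1{p-1}}\ge L,\qquad\lambda=\mu^{-\frac{p-1}{2m}}.
\]
Then
\begin{equation}\label{point}
\|u(t)\|_{L^\infty}\le\mu\ \text{ on }[0,t_1+h],\qquad|u(x_0,t_1)|\ge2^{-\frac p{p-1}}\mu>C_0M_0.
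\end{equation}
By lemma \ref{cauchy}, the last inequality forces $t_1>c_0M_0^{1-p}\ge c_0\mu^{1-p}$. Since $\mu^{p-1}h=L^{p-1}$, it follows that
\begin{equation}\label{Lstar}
\Lambda_*:=\mu^{p-1}\min(h,t_1)\ge c_0M_0^{1-p}L^{p-1}.
\end{equation}
Define
\[
v(y,s)=\mu^{-1}u(x_0+\lambda y,\,t_1+\lambda^{2m}s).
\]
Lemma \ref{cauchy}, applied from time $t_1-c_0\mu^{1-p}$, gives $\|\nabla v(0)\|_{L^\infty(\R^N)}\le C$. Together with (\ref{point}), this yields
\begin{equation}\label{low}
\|v(0)\|_{L^2(B)}\ge c_1>0,
\end{equation}
where $B$ is the unit ball and $c_1$ depends only on the equation.

\medskip

\no{\it Step 3: An estimate on each time scale.} We claim that
\begin{equation}\label{scales}
\int_{-\Lambda}^0\int_B\Big(|\partial_sv|^2+\frac{|v|^{p+1}}\Lambda\Big)dy\,ds\le K\Lambda^{-\gamma}\qquad\text{for }2\le\Lambda\le\Lambda_*.
\end{equation}
We apply proposition \ref{sharp} with $\ell=\Lambda\lambda^{2m}\le\min(h,t_1)$ and $T_0=t_1+\ell<T_1$.

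In case (a), take $R_0=\eta^{-1}\lambda^{1-m}$. For $t\le t_2=t_1+\ell/2$, we have $\tau\ge\lambda^{2m}$ and $\eta^2R^2\lambda^{2m-2}=\tau$. By (\ref{point}), condition (\ref{adm}) holds with the constant function $\lambda$. In case (b), take $R_0=\rho_0$, which is allowed by proposition \ref{radial}.

In both cases, $R_0\ell^\sigma\ge\lambda$ and $R_0\le K\lambda^{1-2m\sigma}$. Since $\gamma=\kappa-N\sigma$, we get
\[
R_0^N\ell^{-\gamma}\le K\lambda^{N-2m\kappa}\Lambda^{-\gamma}.
\]
On the other hand, $\mu^2\lambda^{-2m}=\mu^{p+1}=\lambda^{-2m\kappa}$. Hence the left-hand side of (\ref{scales}) equals
\[
\lambda^{2m\kappa-N}\int_{t_1-\ell}^{t_1}\int_{B(x_0,\lambda)}\Big(|\partial_tu|^2+\frac{|u|^{p+1}}\ell\Big)dx\,dt,
\]
and the claim follows.

\medskip

\no{\it Step 4: Conclusion.} Let $2\le\Lambda\le\Lambda_*$. By (\ref{scales}), there is $s_0\in[-\Lambda,0]$ with $\int_B|v(s_0)|^{p+1}\le K\Lambda^{-\gamma}$. By (\ref{scales}) on the scale $\Lambda_*$ and the Cauchy--Schwarz inequality,
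\[
\|v(0)-v(s_0)\|_{L^2(B)}^2\le K\Lambda\,\Lambda_*^{-\gamma}.
\]
Together with (\ref{low}), this gives
\[
c_1\le K\Lambda^{-\frac\gamma{p+1}}+K\Lambda^{\frac12}\Lambda_*^{-\frac\gamma2}.
\]
Fix $\Lambda_0\ge2$ such that $K\Lambda_0^{-\frac\gamma{p+1}}\le c_1/2$. Either $\Lambda_*<\Lambda_0$, or we may take $\Lambda=\Lambda_0$ and get $\Lambda_*^\gamma\le4K^2\Lambda_0/c_1^2$. In both cases, $\Lambda_*$ is bounded in terms of the equation and $M_0$. By (\ref{Lstar}), so is $L$.\fin

\no{\it Proof of corollary \ref{cT}:} Let $u_{0,k}\to u_0$ in $L^\infty$, with solutions $u_k$ and existence times $T_k$. By continuous dependence, $\liminf T_k\ge T$, and $u_k(t)\to u(t)$ in $L^\infty$ for each $t<T$. Suppose that $T<\infty$ and that $T_k\ge T+\ep$ along a subsequence, for some $\ep>0$. Estimate (\ref{main}) with $T_0=T+\ep$ bounds these solutions on $[0,T]$, uniformly in $k$. Then $u$ is bounded on $[0,T)$, which is a contradiction.\fin

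\appendix

\section{Local estimates}

We recall here two standard facts, in the scale-invariant form used above.

\begin{lem}[Cauchy problem]\label{cauchy}
Problem (\ref{eq}) has a unique maximal mild solution, which depends continuously on $u_0\in L^\infty$. On $(0,T)$, it satisfies the boundary conditions, it is $C^1$ in time with values in $L^\infty$, and it is continuous in time for the norm $\sup_x\|\cdot\|_{H^{2m}(\Omega\cap B(x,1))}$.

Moreover, there are $c_0\in(0,1]$ and $C_0\ge1$, depending only on the equation, with the following property. If $\mu\ge1$ and $\|u(t_0)\|_{L^\infty}\le\mu$, then $T>t_0+c_0\mu^{1-p}$, and
\[
\|\nabla^ju(t_0+t)\|_{L^\infty}\le C_0\,\mu\,t^{-\frac j{2m}}\qquad\text{for }0\le j\le m,\quad0<t\le c_0\mu^{1-p}.
\]
\end{lem}

\no{\it Proof:} Let $\mathcal L$ be the Dirichlet realization of $(-\Delta)^m$ in $L^\infty(\Omega)$. For $\mathrm{Re}\,\zeta>0$, the operator $\zeta\mathcal L$ is strongly elliptic. Hence $-\zeta\mathcal L$ generates an analytic semigroup, and
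\[
\|\nabla^je^{-t\zeta\mathcal L}\|_{L^\infty\to L^\infty}\le Ct^{-\frac j{2m}}\qquad(0\le j<2m,\ 0<t\le1),
\]
locally uniformly in $\zeta$; see \cite{St} and \cite[Section 3.2]{L}. By $(H_A)$, the spectrum of $A^{-1}$ lies in $\{\mathrm{Re}\,\zeta>0\}$. Integrating around it in this half-plane, we see that
\[
U(t)=\frac1{2\pi i}\oint(\zeta-A^{-1})^{-1}e^{-t\zeta\mathcal L}\,d\zeta
\]
is the semigroup of the linear part of (\ref{eq}), and that it satisfies the same bounds.

We solve the Duhamel equation for $U$ by contraction in the norm
\[
X(t)=\sup_{0<t'\le t}\ \sum_{j=0}^m(t')^{\frac j{2m}}\|\nabla^ju(t_0+t')\|_{L^\infty}.
\]
This gives local existence, uniqueness and continuous dependence, and the solution continues as long as it is bounded. By $(H_f)$ and $(H_g)$, we have for $t\le1$
\[
X(t)\le C\mu+Ct\big(1+X(t)^p\big)+Ct^{\frac12}X(t).
\]
A continuity argument gives $X(t)\le C_0\mu$ for $t\le c_0\mu^{1-p}$.

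For positive times, $u$ is locally H\"older continuous in time with values in $W^{m,\infty}$. So is $f+g$, with values in $L^\infty$. Therefore $\partial_tu$ and $\mathcal Lu$ are continuous with values in $L^\infty$, see \cite[Section 4.3]{L}. The $H^{2m}$ statement follows from the elliptic estimate (\ref{adn}) below.\fin

\begin{lem}[Elliptic estimate]\label{elliptic}
Let $x\in\Omega$, $0<\lambda\le1$, and write $\Omega_r=\Omega\cap B(x,r)$. If $u\in H^{2m}_{loc}(\overline\Omega)$ satisfies the boundary conditions of (\ref{eq}), then for $0\le j\le m$,
\[
\int_{\Omega_\lambda}|\nabla^{2m-j}u|^2\le C\lambda^{2j}\int_{\Omega_{2\lambda}}\Big(|\Delta^mu|^2+\lambda^{-2m}|\nabla^mu|^2\Big).
\]
\end{lem}

\no{\it Proof:} The domains $\lambda^{-1}\Omega$ are uniformly smooth for $\lambda\le1$. After rescaling, the local $L^2$ estimates of Agmon, Douglis and Nirenberg \cite{ADN} give
\begin{equation}\label{adn}
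\int_{\Omega_\lambda}|\nabla^{2m-j}u|^2\le C\lambda^{2j}\int_{\Omega_{3\lambda/2}}\Big(|\Delta^mu|^2+\lambda^{-4m}|u|^2\Big).
\end{equation}
If $B(x,3\lambda/2)\subset\Omega$, we apply (\ref{adn}) to $u$ minus a suitable polynomial of degree less than $m$, and conclude by Poincar\'e's inequality. Otherwise, the extension of $u$ by zero vanishes on a fixed proportion of $B(x,2\lambda)$, together with its derivatives of order less than $m$. Poincar\'e's inequality, applied $m$ times, then gives $\int_{\Omega_{2\lambda}}|u|^2\le C\lambda^{2m}\int_{\Omega_{2\lambda}}|\nabla^mu|^2$.\fin

\end{document}
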